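\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hypo}{Hypothesis}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HS}{{\rm HS}}

\begin{document}

\title{Particles and two-body asymptotic completeness for the $\exp(\Phi)_2$-quantum field model at arbitrary coupling in the full $L^1$-regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
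\maketitle

\begin{abstract}
We consider the $\exp(\Phi)_2$-quantum field model on the plane, and more generally positive superpositions of exponential interactions with charges $|\alpha|<\sqrt{8\pi}$, with no restriction on the coupling constant. We prove that the theory describes a particle: the lowest mass $m$ gives an isolated simple mass shell, and the field strength is positive. We also prove that the mass spectrum below $2m$ is discrete, and that Haag--Ruelle scattering theory is complete up to a mass strictly larger than $2m$. No expansion is used. The proofs rest on a Perron--Frobenius argument for gradients of eigenfunctions, and on a count of the finite-volume eigenvalues obtained by exchanging the two periods of a torus.
\end{abstract}

\noindent{\bf Keywords:} H\o egh-Krohn model, Gaussian multiplicative chaos, upper mass gap, asymptotic completeness, logarithmic Sobolev inequality.

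\section{Introduction}

\subsection{Background}

The \emph{$\exp(\Phi)_2$-quantum field model}, or \emph{H\o egh-Krohn model} \cite{Hoe71}, is the probability measure on distributions in two dimensions given formally by
$$
\mu({\rm d}\phi)\ \propto\ \exp\Big(-\lambda\int\exp^\diamond(\alpha\phi)(y)\dd y\Big)\mu_0({\rm d}\phi).
$$
Here $\mu_0$ is the Gaussian free field with covariance $(1-\triangle)^{-1}$, $\exp^\diamond$ is the Wick exponential, and $\lambda>0$ is the coupling constant. Albeverio and H\o egh-Krohn \cite{AH74} discovered that exponential interactions lead to Wightman theories with a mass gap even at strong coupling. Kahane's multiplicative chaos \cite{Kah85} defines the interaction in the whole $L^1$-regime $|\alpha|<\sqrt{8\pi}$. In this regime Hoshino, Kawabi and Kusuoka \cite{HKK} solved the stochastic quantization equation on the torus, and Barashkov and Gubinelli \cite{BG23} constructed the measure on the plane. Further work concerns the decay of correlations \cite{GHR25}, charges of both signs \cite{BD21,CH26}, and the logarithmic Sobolev inequality and mass gap of the sinh-Gordon model \cite{ABBD26}.

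These results do not show that the model describes particles. A gap below the lowest mass $m$ is compatible with a continuum of masses starting at $m$. The scattering theory of Haag and Ruelle \cite{Rue62,Hep65,Ara99} starts from an isolated mass shell, that is, from an \emph{upper gap}. Unitarity of the scattering matrix is a further question, answered by \emph{asymptotic completeness}. The problem of deciding when a field theory has these properties goes back to Haag and Swieca \cite{HS65}.

For weakly coupled $P(\Phi)_2$-models, the upper gap was proved by Glimm, Jaffe and Spencer \cite{GJS74}, and two- and three-body completeness by Spencer and Zirilli \cite{SZ76} and by Combescure and Dunlop \cite{CD82}. These works use convergent expansions around a free field. For the $\Phi^4$-model in the single-phase region, correlation inequalities give a pole of the two-point function for almost every value of the mass, but do not isolate it \cite[Chapter 17]{GJ87}. Lechner \cite{Lec08} proved completeness for models built from a prescribed factorizing scattering matrix. Dybalski and G\'erard \cite{DG14} gave a general criterion for completeness, with an isolated mass shell as a hypothesis. For lattice Ising models, the non-perturbative counterpart of the upper gap is the Ornstein--Zernike theory of Campanino, Ioffe and Velenik \cite{CIV03}. To our knowledge, neither the upper gap nor any form of asymptotic completeness was known at arbitrary coupling for a relativistic model which is not exactly solvable.

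In this paper we prove the upper gap, the discreteness of the mass spectrum below $2m$, and two-body asymptotic completeness in an interval above $2m$, for the $\exp(\Phi)_2$-model at every coupling and in the full $L^1$-regime. The argument has three steps, and the first two concern the Hamiltonian $H_L$ on a circle of length $L$.

The first step isolates the lowest band of $H_L$. The gradient of an eigenfunction is an eigenvector of a Witten Laplacian on one-forms, whose semigroup preserves positivity. We show that the logarithmic Sobolev inequality makes the Perron--Frobenius theorem for this operator uniform in the volume and in the ultraviolet cut-off. Witten Laplacians were introduced in the study of correlations by Helffer and Sj\"ostrand \cite{HeS94}, and used for correlation asymptotics in a semiclassical regime in \cite{Sjo97}. Our uniform estimate is close in spirit to Aida's gap estimate for Schr\"odinger operators \cite{Aid01}, and to the theorem of Benjamini, Kalai and Schramm on noise stable monotone functions \cite{BKS99}.

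The second step counts eigenvalues. The partition function of a torus is symmetric in the two periods. This is Nelson's symmetry, in the form given in \cite{Hoe74}, and it underlies the physical arguments of Cardy \cite{Car86} and L\"uscher \cite{Lus86}. We combine it with polynomial approximation to show that, below $3m$, the smoothed counting function of $H_L$ differs by $O(L)$ from that of non-interacting pairs. This may be seen as a rigorous form of the second order of the virial expansion of \cite{DMB69}.

The third step uses this count as a substitute for the compactness of the Bethe--Salpeter kernel. Pairs of distant particles already account for all but $O(L)$ of the states. At fixed total momentum, what remains is therefore a Hilbert--Schmidt operator, and the method of Enss \cite{Ens78} applies.

The theorems are stated in Section \ref{sec:main}, and the tools which we quote are listed in Section \ref{sec:prel}. Section \ref{sec:circle} constructs the Hamiltonians and the infinite volume limit. Sections \ref{sec:band} and \ref{sec:count} carry out the first two steps. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:mass}, and Theorem \ref{thm3} in Section \ref{sec:AC}. The Appendix contains the approximation lemma used in Section \ref{sec:count}.

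\subsection{Statement of the main theorems}\label{sec:main}

We allow a superposition of charges, as in \cite{AH74}.

\begin{hypo}\label{hyp}
$\lambda$ is a finite nonnegative Borel measure with compact support in $(-\sqrt{8\pi},\sqrt{8\pi})$.
\end{hypo}

This hypothesis is in force throughout. A multiple of $\delta_\alpha$ gives the $\exp(\Phi)_2$-model, and a multiple of $\delta_\alpha+\delta_{-\alpha}$ gives the massive sinh-Gordon model. By scaling, there is no loss in taking the bare mass equal to $1$. We put
$$
\kappa:=\big(1+16\pi\lambda(\R)\big)^{1/2},\qquad Z_0:=\tfrac14e^{-2\kappa}.
$$

Let $\Sigma$ be a flat torus or cylinder, and let $\mu_{0,\Sigma}$ be the centered Gaussian measure with covariance $(1-\triangle)^{-1}$ on $\Sigma$. Let $\phi_\varepsilon$ be the convolution of $\phi$ with a radial compactly supported mollifier at scale $\varepsilon$, and let $C_\varepsilon$ be the variance of $\phi_\varepsilon(y)$ for the free field \emph{on the plane}. For bounded $D\subset\Sigma$, the limit
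$$
V(D):=\lim_{\varepsilon\to0}\int_D\int\exp\Big(\alpha\phi_\varepsilon(y)-\frac{\alpha^2}2C_\varepsilon\Big)\lambda({\rm d}\alpha)\dd y
$$
exists in $L^1(\mu_{0,\Sigma})$ (see \cite{Ber17} and \cite[Section 2]{HKK}). For a torus we define the probability measure $\mu_\Sigma\propto e^{-V(\Sigma)}\mu_{0,\Sigma}$.

As the side of a square torus tends to infinity, $\mu_\Sigma$ converges to a measure $\mu$ on $\mathcal S'(\R^2)$ which satisfies the Osterwalder--Schrader axioms (Proposition \ref{prop:limit}). Let $\cH$, $\Omega$, $H$ and $P$ be the Hilbert space, vacuum, Hamiltonian and momentum of the associated Wightman theory. Let $M=(H^2-P^2)^{1/2}$ be the mass operator. The K\"all\'en--Lehmann measure $\rho$ is defined by writing the covariance of $\mu$ as $\int(s^2-\triangle)^{-1}\rho({\rm d}s)$.

\begin{thm}\label{thm1}
There exist $m\in[1,\kappa]$, and $\delta\in(0,1)$ depending only on $\kappa$, such that:
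\begin{enumerate}
\item The spectrum of $M$ in $[0,m+\delta)$ is $\{0,m\}$.
\item The Poincar\'e group acts irreducibly on $\cH_1:=\ker(M-m)$.
\item The field strength $Z:=\rho(\{m\})$ satisfies $Z\ge Z_0$.
\end{enumerate}
\end{thm}

The K\"all\'en--Lehmann formula then gives Ornstein--Zernike asymptotics, with $K_0$ the modified Bessel function.

\begin{cor}
As $|y|\to\infty$,
$$
\Cov_\mu\big(\phi(0),\phi(y)\big)=\frac Z{2\pi}K_0(m|y|)+O\big(e^{-(m+\delta)|y|}\big).
$$
\end{cor}

Bound states are not excluded, but they are all that can occur below the two-particle threshold.

\begin{thm}\label{thm2}
For every $\varepsilon>0$, the spectral subspace of $M$ for $(0,2m-\varepsilon]$ is a finite direct sum of irreducible representations of the Poincar\'e group. In particular, the spectrum of $M$ in $[0,2m)$ consists of isolated eigenvalues.
\end{thm}

By Theorem \ref{thm1}, Haag--Ruelle theory applies (see \cite{Hep65} and \cite[Chapter 5]{Ara99}; the construction with disjoint velocity supports works in one space dimension). It gives isometries $W_\pm:\cH_1\otimes_s\cH_1\to\cH$ which intertwine the actions of the Poincar\'e group. Their ranges are the spaces of outgoing and incoming two-particle states. Let $\cH_{\rm pp}$ be the closed span of the eigenvectors of $M$. It consists of the vacuum and the one-particle states of all masses.

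\begin{thm}\label{thm3}
Let $\Pi$ be the spectral projection of $M$ for $[0,2m+\delta)$. Then, for either sign,
$$
\Pi\cH=\Pi\cH_{\rm pp}\oplus\Pi\operatorname{Ran}W_\pm .
$$
In particular, $M$ has no singular continuous spectrum below $2m+\delta$, and the scattering operator $W_+^*W_-$ is unitary on the two-particle states of mass less than $2m+\delta$.
\end{thm}

\begin{rem}
We do not prove completeness above $2m+\delta$, and we do not compute the scattering phase. The proofs use the convexity of the interaction and the positive bare mass, so they do not cover the $P(\Phi)_2$-models or the massless sinh-Gordon model.
\end{rem}

\subsection{Notations and preliminaries}\label{sec:prel}

Points of space-time are written $y=(t,x)$, and $S_L=\R/L\Z$ with $L\ge1$. Constants $c,C,C_k$, and those implicit in $\lesssim$ and $O(\cdot)$, never depend on $L$ or on the lattice spacing. Inner products are linear in the second argument, and $\langle r\rangle=(1+r^2)^{1/2}$. We use the following known facts.

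\begin{prop}\label{prop:known}
\begin{enumerate}
\item {\rm(Bakry--\'Emery, see \cite{BGL14})} If $\nu=e^{-2U}{\rm d}q$ is a probability measure on $\R^N$ with $\operatorname{Hess}U\ge1$, then
\begin{equation}\label{LSI}
\int|u|^2\log\frac{|u|^2}{\|u\|^2}\dd\nu\le\int|\nabla u|^2\dd\nu,\qquad
\Var_\nu(u)\le\frac12\int|\nabla u|^2\dd\nu .
\end{equation}
\item Let $\nu$ have a log-concave density with respect to a Gaussian measure $\gamma$ on $\R^N$ with covariance $A^{-1}$. Then
$\int e^{f\cdot q-\nu(f\cdot q)}\dd\nu\le e^{f\cdot A^{-1}f/2}$ {\rm(\cite{BL76})}, and $\nu$ is the image of $\gamma$ under a $1$-Lipschitz map {\rm(\cite{Caf00}; see also \cite{KM12})}.
\item {\rm(\cite{HeS94,Men14})} Suppose moreover that $A$ has nonpositive off-diagonal entries and that the density is $\prod_je^{-v_j(q_j)}$ with smooth convex $v_j$. Then
$$
|\Cov_\nu(F,G)|\le\sum_{i,j}(A^{-1})_{ij}\|\partial_iF\|_{L^2(\nu)}\|\partial_jG\|_{L^2(\nu)} .
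$$
\end{enumerate}
\end{prop}

\begin{thm}[{\cite[Theorem 25]{Sha16}}]\label{thm:Shamov}
Let $X_N$ be centered Gaussian fields with bounded covariances on a torus, and let $X$ be a log-correlated field in the same Gaussian space. Suppose that:
\begin{itemize}
\item $\mathbb E[\xi X_N(\cdot)]\to\mathbb E[\xi X(\cdot)]$ in measure for each $\xi$ in that space;
\item the covariance kernels of $X_N$ converge in measure to that of $X$;
\item the variables $\int\exp^\diamond(X_N)\dd y$ are uniformly integrable.
\end{itemize}
Then these variables converge in $L^1$ to the total mass of the multiplicative chaos of $X$.
\end{thm}

Finally, let $F$ be a smooth function on a closed cube. Truncating its Chebyshev series gives polynomials $F_d$, of degree at most $d$ in each variable, such that for all $r$ and $k$
\begin{equation}\label{Cheb}
\|F-F_d\|_{C^r}\le C_{r,k}\,d^{-k},\qquad\sum|\text{coefficients of }F_d|\lesssim e^{Cd}.
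\end{equation}
The prefactors are controlled by finitely many derivatives of $F$, and the constant in the exponent depends only on the cube.

\section{Hamiltonians on a circle and the infinite volume limit}\label{sec:circle}

\subsection{The transfer semigroup}

The free field on $\R\times S_L$ is a stationary Ornstein--Uhlenbeck process $(X_t)$, whose transition semigroup $e^{-tH_L^0}$ is of trace class. Put
$$
\mathcal T_tF:=\mathbb E\big[F(X_t)\,e^{-V([0,t]\times S_L)}\,\big|\,X_0\big].
$$
The functional $V$ is nonnegative, locally finite, local and additive, and almost surely it gives no mass to a fixed line. Hence $\mathcal T_t$ is a strongly continuous, self-adjoint, positivity improving semigroup. Its kernel is dominated by the free one. So $\mathcal T_t$ is Hilbert--Schmidt for all $t>0$, and therefore of trace class.

We write $\mathcal T_t$ as a scalar multiple of $e^{-tH_L}$, where $H_L$ has eigenvalues
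$$
0<E_1(L)\le E_2(L)\le\cdots
$$
and a positive normalized ground state $\Omega_L$. Let $\cH_L$ be the Hilbert space, let $e^{-ixP_L}$ be the translation by $x$, and let $\cH_L(p)=\ker(P_L-p)\ominus\mathbb C\Omega_L$ for $p\in\frac{2\pi}L\Z$. Let $\mu_L$ be the law of the stationary Markov process obtained from $e^{-tH_L}$ by the ground state transformation. We set
$$
z(T,L):=\log\Tr e^{-TH_L}.
$$

Let $\Sigma$ be the torus with periods $(0,L)$ and $(T,s)$. Given the values on the boundary of a strip, the free fields on $\Sigma$ and on the cylinder have the same law inside the strip. This gives the usual trace formula: if $F$ is bounded and depends on the field in a time interval of length $\ell<T$, then
$$
\mu_\Sigma(F)=\frac{\Tr\big(K_F\,e^{-(T-\ell)H_L}e^{isP_L}\big)}{\Tr\big(e^{-TH_L}e^{isP_L}\big)} .
$$
Here $(\Omega_L,K_F\Omega_L)=\mu_L(F)$, and the kernel of $K_F$ is dominated by that of $\|F\|_\infty e^{-\ell H_L}$, so that $\|K_F\|\le\|F\|_\infty$. Separating the ground state in both traces, we get
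\begin{equation}\label{torus-cyl}
|\mu_\Sigma(F)-\mu_L(F)|\le4\|F\|_\infty\big(e^{z(T-\ell,L)}-1\big).
\end{equation}

\begin{lem}[Nelson's symmetry]
There is a real function $e$ such that
\begin{equation}\label{Nelson}
z(T,L)-Te(L)=z(L,T)-Le(T),\qquad T,L\ge1.
\end{equation}
\end{lem}

\begin{proof}
For the rectangular torus $\Sigma$ we have $\Tr\mathcal T_T=\Tr e^{-TH^0_L}\int e^{-V(\Sigma)}\dd\mu_{0,\Sigma}$, and the integral is symmetric in $(T,L)$. By Poisson summation,
$$
\log\Tr e^{-TH_L^0}=\frac{TL}{8\pi}\sum_{j\ne0}\sum_{k\in\Z}\int_0^\infty\exp\Big(-s-\frac{j^2T^2+k^2L^2}{4s}\Big)\frac{{\rm d}s}{s^2}.
$$
This becomes symmetric when the terms with $j=0$, $k\neq0$ are added. Their sum is $T$ times a function of $L$, and so is $\log\Tr\mathcal T_T-z(T,L)$.
\end{proof}

\subsection{Lattice approximation}

We discretize space only. Let $N$ be odd, $a=L/N$, $x_j=ja$ for $j\in\Z/N\Z$, and $q_j=\sqrt a\,\phi(x_j)$. Let $\triangle_a$ be the nearest neighbor Laplacian and $D_N=(1-\triangle_a)^{1/2}$. On $L^2(\R^N)$ consider
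$$
-\tfrac12\triangle_q+\mathcal P,\qquad
\mathcal P(q)=\tfrac12|D_Nq|^2+a\sum_jv(q_j/\sqrt a),\qquad
v(s)=\int e^{\alpha s-\alpha^2c_N/2}\lambda({\rm d}\alpha).
$$
Here $c_N+d_L$ is the variance of $\phi(x_j)$ in the free ground state, where $d_L=\frac1{2\pi}\sum_{k\ne0}K_0(|k|L)$. This matches the normalization of $V$. We fix $L_0$ such that $e^{4\pi d_L}\le2$ for $L\ge L_0$.

Let $e^{-U}$ be the normalized ground state. After the ground state transformation, the Hamiltonian becomes
$$
H_{L,N}=-\tfrac12\triangle_q+\nabla U\cdot\nabla\quad\text{on }L^2(\nu),\qquad\nu=e^{-2U}{\rm d}q .
$$
We write $U''=(U_{jk})$ for the Hessian of $U$.

\begin{lem}\label{lem:lattice}
\begin{enumerate}
\item $U''\ge D_N\ge1$, and $U_{jk}\le0$ for $j\ne k$.
\item $\log\Tr e^{-TH_{L,N}}\le CLe^{-T}$ for $T,L\ge1$.
\item $N^{-1}\int\sum_{j,k}U_{jk}\dd\nu\le\kappa$ for $L\ge L_0$.
\end{enumerate}
\end{lem}

\begin{proof}
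(i) The ratio of $e^{-U}$ to the free ground state $e^{-q\cdot D_Nq/2}$ is the limit, as $T\to\infty$, of multiples of
$$
\mathbb E\exp\Big(-a\int_0^T\sum_jv\big((e^{-tD_N}q+Y_t)_j/\sqrt a\big)\dd t\Big),
$$
where $Y$ is a Gaussian process which does not depend on $q$. These functions of $q$ are log-concave by Pr\'ekopa's theorem (cf.\ \cite{BL76}). Hence $U''\ge D_N$.

The heat kernel and $e^{-s\mathcal P}$ are log-supermodular, and this property is preserved by products and by integration over some of the variables \cite{KR80}. We apply Trotter's formula to the initial function $e^{-|q|^2}$ and let the time tend to infinity. It follows that $e^{-U}$ is log-supermodular, that is, $U_{jk}\le0$ for $j\neq k$.

(ii) We follow \cite{Mil18}. By (i) and Proposition \ref{prop:known}(ii), $\nu$ is the image of the free ground state measure under a contraction. Composition with this map preserves $L^2$-norms and does not increase Dirichlet integrals. By the min-max principle, each eigenvalue of $H_{L,N}$ is at least the corresponding free eigenvalue. The symbol of $D_N$ is at least $(1+4p^2/\pi^2)^{1/2}$ for $|p|\le\pi/a$. Thus the left-hand side is at most
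$$
-\sum_{p\in\frac{2\pi}L\Z}\log\big(1-e^{-T(1+4p^2/\pi^2)^{1/2}}\big)\le CLe^{-T}.
$$

(iii) Let $\bar q=N^{-1/2}\sum_jq_j$, $\bar\partial=N^{-1/2}\sum_j\partial_j$ and $a_k=(\bar q,H_{L,N}^k\bar q)$. We have $H_{L,N}\bar q=\bar\partial U$ and $H_{L,N}\bar\partial U=\bar\partial\mathcal P$. Integration by parts gives
$$
2a_1=1,\qquad2a_2=\int\bar\partial^2U\dd\nu,\qquad2a_3=\int\bar\partial^2\mathcal P\dd\nu=1+\int v''\dd\nu .
$$
The quantity to be bounded is $2a_2\le(2a_1\cdot2a_3)^{1/2}$. Now $v''\le8\pi v$. By the variational principle, $\int v\dd\nu$ is at most the expectation of $v$ in the free ground state, which is $\int e^{\alpha^2d_L/2}\lambda({\rm d}\alpha)\le2\lambda(\R)$.
\end{proof}

In the next lemma, a test function is either a smooth function with compact support or a sharp-time function $\delta_t\otimes k$ with $k$ smooth. We write $G_L$ for the free covariance on $\R\times S_L$.

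\begin{lem}\label{lem:conv}
As $N\to\infty$, the joint laws and moments of the stationary lattice field, paired with finitely many test functions, converge to those of $\mu_L$. Moreover:
\begin{enumerate}
\item The $j$-th eigenvalue of $H_L$ on $\cH_L(p)$ is at least the upper limit of the corresponding eigenvalues of $H_{L,N}$. In particular,
\begin{equation}\label{tracebound}
z(T,L)\le CLe^{-T}\quad(T,L\ge1),\qquad E_1(L)\ge1 .
\end{equation}
\item For real $f$, the centered field $\phi^\circ=\phi-\mu_L(\phi)$ satisfies
\begin{equation}\label{subG}
\mu_L\big(e^{\phi^\circ(f)}\big)\le e^{G_L(f,f)/2}.
\end{equation}
\item If $F$ and $F'$ are polynomials in variables $\phi(f_i)$ and $\phi(f'_j)$ respectively, then
\begin{equation}\label{cov}
|\Cov_{\mu_L}(F,F')|\le\sum_{i,j}G_L(|f_i|,|f'_j|)\,\|\partial_iF\|_{L^2}\|\partial_jF'\|_{L^2}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
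First take time periodic with period $T$. We build the free lattice field from the Gaussian Fourier coefficients of the continuum field with $|p|<\pi/a$, and extend it as a step function in $x$. The first two conditions of Theorem \ref{thm:Shamov} then hold with convergence in $L^2$, by the Fourier series.

The lattice covariance is at most $-\frac1{2\pi}\log(|y-y'|\vee a)$ plus a constant independent of $N$. By Kahane's convexity inequality and the moment bounds for multiplicative chaos (\cite{Kah85}; see \cite[Section 2.3]{HKK}), the total masses are bounded in $L^r$ for some $r>1$. So Theorem \ref{thm:Shamov} applies for each $\alpha$. After integration over $\alpha$, the lattice interaction converges to $V(\Sigma)$ in $L^1$. As the interaction is nonnegative, the measures on the torus converge.

The estimate \eqref{torus-cyl} with $s=0$ also holds on the lattice, and by Lemma \ref{lem:lattice}(ii) its right-hand side tends to zero as $T\to\infty$ uniformly in $N$. Hence the laws on the cylinder converge.

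If time is discretized too, \eqref{subG} and \eqref{cov} are Proposition \ref{prop:known}(ii) and (iii). The first bound shows that the moments converge along with the laws, so both bounds survive the limits. Finally, centered polynomials of total momentum $p$ in the time-zero Fourier modes give a dense subspace of $\cH_L(p)$. Their inner products, and the matrix elements of $e^{-H}$ between them, converge as $N\to\infty$. So (i) follows from the min-max principle, Fatou's lemma and Lemma \ref{lem:lattice}(ii).
\end{proof}

\subsection{The infinite volume limit}

The existence of the theory on the plane is known in the cases treated in \cite{AH74,BG23}. We include a proof because we need the rate of convergence.

\begin{prop}\label{prop:limit}
There is a probability measure $\mu$ on $\mathcal S'(\R^2)$ such that
\begin{equation}\label{TV}
|\mu_L(F)-\mu(F)|\le Ce^{-L/3}\|F\|_\infty
\end{equation}
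whenever $F$ depends on the field in $[-L/4,L/4]^2$. It is also the limit of the measures on square tori. It satisfies \eqref{subG}, \eqref{cov} with $L=\infty$ and the Osterwalder--Schrader axioms of {\rm\cite[Section 6.1]{GJ87}}, and $H\ge1$ on $\Omega^\perp$.
\end{prop}

\begin{proof}
Let $L\le L'\le2L$. We pass from $\R\times S_L$ to $S_L\times S_L$, then to $S_L\times\R$, then to $S_L\times S_{L'}$, and finally to $\R\times S_{L'}$. By \eqref{torus-cyl}, used in both directions, and \eqref{tracebound}, each step changes the expectation of $F$ by at most $CLe^{-L/2}\|F\|_\infty$. Summing over dyadic scales gives $\mu$ and \eqref{TV}.

The bounds \eqref{subG} and \eqref{cov}, translation invariance, reflection positivity and the gap $E_1(L)\geq1$ pass to the limit. They give all the axioms except rotation invariance. Fix $\vartheta\in(0,\pi)$, and let $\Sigma$ have periods $(0,L)$ and $L(\sin\vartheta,\cos\vartheta)$. By \eqref{torus-cyl} and \eqref{tracebound}, $\mu_\Sigma\to\mu$ locally as $L\to\infty$. The measure $\mu_\Sigma$ is invariant under the reflection which exchanges the two periods, so the same holds for $\mu$. These reflections generate $O(2)$.
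\end{proof}

We use the index $L=\infty$ for objects on the plane. By Lorentz invariance, $M\ge1$ on $\Omega^\perp$. The Stone--von Neumann theorem, applied to the rapidity and the boosts, gives
\begin{equation}\label{fiber}
\Omega^\perp=L^2\big(\R,\tfrac{{\rm d}p}{2\pi}\big)\otimes\cK,\qquad P=p,\qquad H(p)=(p^2+M^2)^{1/2},
\end{equation}
where $M$ acts on $\cK$. The Poincar\'e invariant subspaces of $\Omega^\perp$ are the spaces $L^2\otimes\cK'$ with $\cK'$ reducing $M$. If an operator $X$ on $\Omega^\perp$ commutes with $P$, we write $X(p)$ for its fibers.

\section{The one-particle band}\label{sec:band}

Put $\hat\phi_p=L^{-1/2}\int_{S_L}e^{ipx}\phi^\circ(0,x)\dd x$, so that $\hat\phi_p\Omega_L\in\cH_L(p)$. The main result of this section is the following.

\begin{thm}\label{thm:band}
There is $\delta\in(0,1)$, depending only on $\kappa$, such that for all $L\ge L_0$:
\begin{enumerate}
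\item $E_1(L)\le\kappa$, and $E_1(L)$ is an eigenvalue on $\cH_L(0)$.
\item On each $\cH_L(p)$, the operator $H_L$ has at most one eigenvalue below $E_1(L)+\delta$, counted with multiplicity.
\item If $\psi$ is a normalized eigenvector for such an eigenvalue $E$, then $|(\psi,\hat\phi_p\Omega_L)|^2\ge Z_0/(2E)$.
\end{enumerate}
\end{thm}

\subsection{Gradients of eigenfunctions}

In this subsection we work on the lattice, with $L\ge L_0$. Let $E_1^N$ be the first nonzero eigenvalue of $H_{L,N}$, and let $\|\cdot\|$ be the norm of $L^2(\nu)$.

\begin{lem}\label{lem:PF}
We have $E_1^N\le\kappa$, and this eigenvalue occurs at momentum zero. There is a smooth function $g>0$ with
\begin{equation}\label{gbounds}
\|g\|=1,\qquad\int|\nabla g|^2\dd\nu\le2\kappa,\qquad\int|\nabla\log g|^2\dd\nu\le2\kappa,
\end{equation}
and with the following property. If $\psi$ is an eigenfunction of $H_{L,N}$ with a definite momentum and eigenvalue $E>0$, then $u=\partial_0\psi/\|\partial_0\psi\|$ satisfies
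\begin{equation}\label{ubounds}
\int|\nabla u|^2\dd\nu\le2E,\qquad\int g^2\,|\nabla(u/g)|^2\dd\nu\le2(E-E_1^N).
\end{equation}
\end{lem}

\begin{proof}
On vector fields $\mathbf u=(u_j)$, with squared norm $N^{-1}\sum_j\|u_j\|^2$, consider the operator $\mathbf H=H_{L,N}\otimes1+U''$. Its quadratic form is
$$
\cQ(\mathbf u)=\frac1N\int\Big(\frac12\sum_j|\nabla u_j|^2+\sum_{j,k}U_{jk}\bar u_ju_k\Big)\dd\nu .
$$
The coefficients are smooth and $U''\ge1$, so $\mathbf H$ is essentially self-adjoint on $C_c^\infty$. It has compact resolvent since $\mathbf H\ge H_{L,N}\otimes1$. Differentiating $H_{L,N}\psi=E\psi$ gives $\mathbf H\nabla\psi=E\nabla\psi$, and $\nabla\psi$ is square integrable. Hence the lowest eigenvalue $E_*$ of $\mathbf H$ satisfies $E_*\le E_1^N$.

Since $U_{jk}\le0$ for $j\ne k$, replacing each $u_j$ by $|u_j|$ does not increase $\cQ$. So $\mathbf H$ has a nonnegative ground state. Averaging over lattice translations, we obtain a ground state $\mathbf g$ with components $g_j=g\circ\tau_j$, where $(\tau_jq)_i=q_{i+j}$ and $\|g\|=1$. The function $g$ is smooth and satisfies $(H_{L,N}+U_{00}-E_*)g\ge0$. By the strong maximum principle, $g>0$.

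The constant field $\mathbf 1$ is the gradient of $\sum_jq_j$. It is therefore an $L^2$-convergent sum of gradients of eigenfunctions with momentum zero. It is not orthogonal to $\mathbf g$, so one of these eigenfunctions has eigenvalue $E_*$. Thus $E_1^N=E_*\le\cQ(\mathbf 1)\le\kappa$, by Lemma \ref{lem:lattice}(iii).

Let $\mathbf u\in C_c^\infty$ and $F_j=u_j/g_j$. Testing the equation $\mathbf H\mathbf g=E_*\mathbf g$ against $(g_j|F_j|^2)_j$ gives
$$
\cQ(\mathbf u)-E_*\|\mathbf u\|^2=\frac1{2N}\int\Big(\sum_jg_j^2|\nabla F_j|^2-\sum_{j\ne k}U_{jk}\,g_jg_k|F_j-F_k|^2\Big)\dd\nu .
$$
The second term contributes a nonnegative amount. By Fatou's lemma we conclude that
\begin{equation}\label{Picone}
\frac1{2N}\sum_j\int g_j^2\,|\nabla(u_j/g_j)|^2\dd\nu\le\cQ(\mathbf u)-E_*\|\mathbf u\|^2
\end{equation}
on the whole form domain.

The choice $\mathbf u=\mathbf 1$ gives the last bound in \eqref{gbounds}, and the middle one follows from $\cQ(\mathbf g)=E_*$ and $U''\ge0$. If $\psi$ has momentum $p$, then $\partial_j\psi=e^{ipx_j}(\partial_0\psi)\circ\tau_j$. So for $\mathbf u=\nabla\psi/\|\partial_0\psi\|$ all the terms of the sum in \eqref{Picone} are equal, and $\cQ(\mathbf u)=E$. This gives \eqref{ubounds}.
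\end{proof}

The next lemma does not involve the dimension $N$.

\begin{lem}\label{lem:overlap}
There is $\delta\in(0,1)$, depending only on $\kappa$, with the following property. Let $\nu$ satisfy \eqref{LSI}, let $g>0$ satisfy \eqref{gbounds}, and let $u$ be a smooth complex function with
$$
\|u\|=1,\qquad\int|\nabla u|^2\dd\nu\le2\kappa+2,\qquad\int g^2|\nabla(u/g)|^2\dd\nu\le2\delta .
$$
Then $|\int u\dd\nu|^2\ge Z_0$.
\end{lem}

\begin{proof}
By Jensen's inequality for the probability measure $g^2\nu$, and by \eqref{LSI},
\begin{equation}\label{L1}
\int g\dd\nu\ge\exp\Big(-\int g^2\log g\dd\nu\Big)\ge e^{-\kappa}.
\end{equation}
The Paley--Zygmund inequality then gives $\nu(g\ge e^{-\kappa}/2)\ge e^{-2\kappa}/4$. Also $\Var_\nu(\log g)\le\kappa$ by \eqref{LSI}. Together these imply $\|\log g\|\le C(\kappa)$.

Suppose that the lemma is false. Then there are $\nu_n,g_n,u_n$ which satisfy the hypotheses with $\delta_n\to0$, and such that $|\int u_n\dd\nu_n|<e^{-\kappa}/2$. The laws of $F_n=u_n/g_n$ under $\nu_n$ are tight, and we may assume that they converge.

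Let $\Theta:\mathbb C\to[-1,1]$ be $1$-Lipschitz. For $K\ge1$, put $\theta_n=\min\{1,(2+K^{-1}\log g_n)_+\}$. This function vanishes where $g_n\le e^{-2K}$. By \eqref{LSI},
$$
\Var\big(\theta_n\Theta(F_n)\big)\le\int\theta_n^2|\nabla F_n|^2\dd\nu_n+\int|\nabla\theta_n|^2\dd\nu_n\le2\delta_ne^{4K}+2\kappa K^{-2}.
$$
Moreover $\nu_n(\theta_n\ne1)\le C(\kappa)^2K^{-2}$. Letting $n\to\infty$ and then $K\to\infty$, we find that $\Var\Theta(F_n)\to0$. As $\Theta$ is arbitrary, $F_n$ converges in probability to a constant $b$.

It follows that $u_n-bg_n\to0$ in probability. The variables $|u_n|^2$ and $g_n^2$ are uniformly integrable by \eqref{LSI}, so $\|u_n-bg_n\|\to0$. Hence $|b|=1$, and \eqref{L1} gives $\liminf|\int u_n\dd\nu_n|\ge e^{-\kappa}$. This is a contradiction.
\end{proof}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm:band}}]
We first prove the statements for $H_{L,N}$, with $\delta$ from Lemma \ref{lem:overlap}. Statement (i) is in Lemma \ref{lem:PF}. Let $\psi$ be a normalized eigenfunction with momentum $p$ and eigenvalue $E\in(0,E_1^N+\delta)$. On the lattice, $\hat\phi_p$ is $N^{-1/2}\sum_je^{ipx_j}q_j$ minus its mean. Therefore
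$$
E\,(\hat\phi_p,\psi)=\frac12\int\nabla\overline{\hat\phi_p}\cdot\nabla\psi\dd\nu=\frac{\sqrt N}2\int\partial_0\psi\dd\nu,\qquad N\|\partial_0\psi\|^2=2E .
$$
Lemmas \ref{lem:PF} and \ref{lem:overlap} now give $|(\hat\phi_p,\psi)|^2\ge Z_0/(2E)$, which is (iii).

If there were two independent eigenfunctions of this kind with momentum $p$, a nonzero linear combination $\psi$ would satisfy $\int\partial_0\psi\dd\nu=0$. Gradients of orthogonal eigenfunctions are orthogonal, so $\cQ(\nabla\psi)\le(E_1^N+\delta)\|\nabla\psi\|^2$. By \eqref{Picone}, the function $\partial_0\psi/\|\partial_0\psi\|$ would then contradict Lemma \ref{lem:overlap}. This proves (ii).

Now let $N\to\infty$. By Lemma \ref{lem:conv}, the spectral measures of $\hat\phi_p$ converge weakly, since their Laplace transforms converge. By (iii), every limit point of lattice eigenvalues below $E_1^N+\delta$ at momentum $p$ is an atom of the limit measure, with the same lower bound on its mass. In particular it is an eigenvalue of $H_L$ on $\cH_L(p)$. Taking $p=0$ gives $E_1(L)\le\liminf E_1^N$, while Lemma \ref{lem:conv}(i) gives $\limsup E_1^N\le E_1(L)$. This proves (i), and then (ii) follows from Lemma \ref{lem:conv}(i).

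Finally, let $E<E_1(L)+\delta$ be an eigenvalue on $\cH_L(p)$. By Lemma \ref{lem:conv}(i), the lowest lattice eigenvalues at momentum $p$ have a limit point not exceeding $E$. It equals $E$ by (ii), and this gives (iii).
\end{proof}

\subsection{The band on large circles}

Let $\mathfrak B_L$ be the set of momenta $p$ for which the eigenvalue in Theorem \ref{thm:band}(ii) exists, and call this eigenvalue $\omega_L(p)$. We define
$$
m:=\min\supp\rho,\qquad\omega(p):=(p^2+m^2)^{1/2}.
$$

\begin{prop}\label{prop:bandlimit}
We have $E_1(L)\to m\in[1,\kappa]$ as $L\to\infty$, and $\rho(\{m\})\ge Z_0$. The sets $\mathfrak B_L$, $L\ge L_0$, lie in a fixed bounded interval. For each $\delta'<\delta$, the difference $\omega_L(p)-\omega(p)$ tends to zero uniformly on $\{p\in\mathfrak B_L:\omega_L(p)\le m+\delta'\}$.
\end{prop}

\begin{proof}
Let $\varsigma_{L,p}$ be the spectral measure of $H_L$ in the vector $\hat\phi_p\Omega_L$. Its Laplace transform is the spatial Fourier transform of the covariance of $\mu_L$. Let $p_L\to p$, and smear the fields in space with a function whose Fourier transform does not vanish at $p$. By \eqref{TV}, \eqref{subG} and \eqref{cov}, these Laplace transforms converge. Hence
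$$
\varsigma_{L,p_L}\longrightarrow\varsigma_p:=\int\frac{\delta_{\sqrt{p^2+s^2}}}{2\sqrt{p^2+s^2}}\,\rho({\rm d}s)\qquad\text{weakly}.
$$
Let $m_*\in[1,\kappa]$ be a limit point of $E_1(L)$. By Theorem \ref{thm:band}, $\varsigma_0$ has an atom of mass at least $Z_0/(2m_*)$ at $m_*$, and no other mass in $[0,m_*+\delta)$. So $m_*=m$, $\rho(\{m\})\ge Z_0$ and $\rho((m,m+\delta))=0$.

For $p\in\mathfrak B_L$, Theorem \ref{thm:band}(iii) and \eqref{subG} give
$$
\frac{Z_0}{2\omega_L(p)}\le\|\hat\phi_p\Omega_L\|^2\le\frac1{2\sqrt{1+p^2}},
$$
so $|p|\le(\kappa+1)/Z_0$. Finally, if $p_L\to p$ and $\omega_L(p_L)\to E\le m+\delta'$, then $E$ is an atom of $\varsigma_p$. The only possible atom below $m+\delta$ is $\omega(p)$.
\end{proof}

\section{Counting eigenvalues}\label{sec:count}

Let $n_L=\sum_{j\ge1}\delta_{E_j(L)}$ be the counting measure of the nonzero eigenvalues, and put
$$
\sigma_L:=\frac1L\Big(n_L-\frac12\,n_L*n_L\Big).
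$$
These are the first two terms of $L^{-1}\log(\delta_0+n_L)$ in the convolution algebra. Above $2m$, each of $n_L$ and $n_L*n_L$ grows at least like $L^2$, so the following theorem expresses a cancellation. Its proof uses only \eqref{Nelson}, \eqref{tracebound} and $E_1(L)\to m$.

\begin{thm}\label{thm:count}
For every $f\in C_c^\infty((0,3m))$, the limit $\lim_{L\to\infty}\sigma_L(f)$ exists and is finite.
\end{thm}

\begin{proof}
Choose $m'<m$ with $\supp f\subset(0,3m')$. Let $L$ be so large that $E_1(L')\ge m'$ for all $L'\ge L$. From now on $L\le L'\le2L$. We rewrite \eqref{Nelson} as
$$
\frac{z(T,L)}L=T\,\frac{e(L)}L-e(T)+\frac{z(L,T)}L .
$$
With $T=L'$ and \eqref{tracebound}, this gives $|e(L)/L-e(L')/L'|\lesssim L^{-1}e^{-L}$. Subtracting the identity for $L'$ from the identity for $L$, we then obtain
\begin{equation}\label{zdiff}
\Big|\frac{z(T,L)}L-\frac{z(T,L')}{L'}\Big|\lesssim e^{-L},\qquad1\le T\le L .
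\end{equation}

Let $r(T)=\int e^{-TE}n_{L'}({\rm d}E)$, so that $z(T,L')=\log(1+r(T))$, and let $T_0=2\log L$. For large $L$, \eqref{tracebound} gives $r(T_0)\le1$. Hence $r(T)\le L^{2m'}e^{-m'T}$ for $T\ge T_0$. The Laplace transform of $L'\sigma_{L'}$ is $r-r^2/2$, and $|\log(1+r)-r+r^2/2|\le r^3$ for $r\geq0$. These bounds hold in particular for $L'=L$. With \eqref{zdiff} they yield
\begin{equation}\label{Lap}
\Big|\int e^{-TE}(\sigma_L-\sigma_{L'})({\rm d}E)\Big|\lesssim L^{6m'}e^{-3m'T}+e^{-L},\qquad T_0\le T\le L .
\end{equation}

We apply Lemma \ref{lem:approx} with $b=3m'$ and $d=\lfloor\sqrt L\rfloor$. It gives a sum $f_d(E)=\sum_{d\le T\le Cd}c_Te^{-TE}$. For large $L$ all these $T$ lie in $[T_0,L]$, so \eqref{Lap} and \eqref{coeff} give
$$
|(\sigma_L-\sigma_{L'})(f_d)|\lesssim L^{6m'}e^{-d}+e^{Cd-L}.
$$
On the other hand, \eqref{weighted} and $r(T_0)\le1$ give, for every $k$,
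$$
|\sigma_{L'}(f-f_d)|\le C_kd^{-k}e^{3m'T_0}\big(r(T_0)+r(T_0)^2\big)\le2C_kL^{6m'}d^{-k},
$$
and the same holds for $\sigma_L$. Taking $k$ large, we obtain $|\sigma_L(f)-\sigma_{L'}(f)|\lesssim L^{-1}$. Summation over dyadic scales shows that $\sigma_L(f)$ is Cauchy.
\end{proof}

\begin{cor}\label{cor:count}
If $f\in C_c^\infty((0,2m))$, then $\Tr f(H_L)=O(L)$.
\end{cor}

\begin{proof}
The measure $n_L*n_L$ is supported in $[2E_1(L),\infty)$, so $\Tr f(H_L)=L\sigma_L(f)$ for large $L$.
\end{proof}

\section{The mass spectrum in infinite volume}\label{sec:mass}

\subsection{Cluster estimates in real time}

Let $L\le\infty$, and let $\phi^\circ(k)$ denote the centered time-zero field. We apply \eqref{subG} to ${\bf1}_{[0,T]}\otimes k$ and use the Feynman--Kac formula. As in \cite[Chapter 19]{GJ87}, this gives the form bound
\begin{equation}\label{phibound}
\pm\phi^\circ(k)\le H_L+\tfrac12\|k\|_{L^2}^2,\qquad k\text{ real}.
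\end{equation}
Let $h\in\mathcal S(\R^2)$ have a compactly supported Fourier transform $\hat h(E,p)=\int e^{iEt-ipx}h\dd t\dd x$. We call
$$
B=\int e^{itH_L}\phi^\circ\big(h(t,\cdot)\big)e^{-itH_L}\dd t
$$
the \emph{smeared field} with test function $h$; for $L<\infty$, $h$ is periodized in $x$. This operator changes energy and momentum by amounts in $\supp\hat h$. By \eqref{phibound}, it maps the space of vectors of bounded energy into itself. We write $B(x)$ for its translate by $x$.

The next lemma is Ruelle's cluster estimate \cite{Rue62}, made uniform in the volume.

\begin{lem}\label{lem:cluster}
Let $B_1,\dots,B_n$ be smeared fields, and let $w_L(\mathbf x)$ be the truncated vacuum expectation of $B_1(x_1)\cdots B_n(x_n)$. If $x_1=0$ and $|x_i|\le L/2$, then for every $k$
$$
|w_L(\mathbf x)|\le C_k(1+|\mathbf x|)^{-k}\quad(L\le\infty),\qquad|w_L(\mathbf x)-w_\infty(\mathbf x)|\le C_kL^{-k}.
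$$
If the $\hat h_i$ are supported in a fixed compact set, $C_k$ is bounded by a product of Schwartz seminorms of the $h_i$.
\end{lem}

\begin{proof}
We use a partition of unity in $x$, and then Fourier series in $x$. This writes each $h_i$ as a sum of products $a_i(t)k_i(x)$, where $|k_i|\le1$, $k_i$ is supported in an interval of length $2$, and $\hat a_i$ is supported in a fixed compact set. The seminorms of $a_i$ decrease rapidly with the position of the interval and with the frequency. It is therefore enough to treat products. We absorb the translations into the $k_i$, and denote by $R$ the diameter of the union of their supports.

Let $u_L$ be the Fourier transform, in the time differences, of the truncated expectation of the fields $e^{it_iH_L}\phi^\circ(k_i)e^{-it_iH_L}$. By \eqref{phibound} and the nuclear theorem, the $u_L$ form a bounded family of tempered distributions on $\R^{n-1}$. They are supported in $[0,\infty)^{n-1}$. The quantity to be estimated is $u_L(\Gamma)$, where $\Gamma\in C_c^\infty(\R^{n-1})$ is built from the $\hat a_i$.

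The Laplace transform $S_L(T_1,\dots,T_{n-1})$ of $u_L$ is the joint cumulant under $\mu_L$ of $n$ sharp-time fields, with time gaps $T_j$. The $n$ fields can be split into two groups at spatial distance at least $R/n-2$. A cumulant is a sum of terms each of which contains a covariance between the two groups. So \eqref{subG} and \eqref{cov} give $|S_L|\le Ce^{-cR}$, uniformly in the $T_j$.

Write $\Gamma(E)=e^{-\sum E_j}F(e^{-E_1},\dots,e^{-E_{n-1}})$ for $E\in[-1,\infty)^{n-1}$, with $F$ smooth on $[0,e]^{n-1}$. For any function of this form, $|u_L(\Gamma)|\le C\|F\|_{C^r}$ with a fixed $r$. Replacing $F$ by the polynomial $F_d$ of \eqref{Cheb}, we obtain
\begin{equation}\label{transfer}
|u_L(\Gamma)|\le C_kd^{-k}+Ce^{Cd}\max_{1\le T_j\le d+1}|S_L(T)| .
\end{equation}
The choice $d=\lceil\sqrt R\,\rceil$ proves the first estimate.

For the second estimate, terms in which some $k_i$ is not supported in $[-L/4,L/4]$ contribute $O(L^{-k})$ to both $w_L$ and $w_\infty$. This follows from the first estimate and the rapid decrease of the seminorms. For the other terms we use \eqref{transfer} for $u_L-u_\infty$, with $d=\lfloor\sqrt L\rfloor$. On the range of $T$ which occurs there, $|S_L-S_\infty|\le Ce^{-cL}$ by \eqref{TV} and \eqref{subG}.
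\end{proof}

A \emph{test vector} is a vector $A=B_1\cdots B_n\Omega_L-(\Omega_L,B_1\cdots B_n\Omega_L)\Omega_L$, defined for all $L\le\infty$ by the same test functions. We write $A(x)$ for its translate. Let $X_L$, $L\le\infty$, be bounded operators on $\Omega_L^\perp$ which commute with translations. We say that the family is \emph{convergent} if, for all test vectors $A$ and $A'$, the functions
$$
x\longmapsto{\bf1}_{|x|\le L/2}\,\big(A,X_LA'(x)\big)
$$
are dominated by one integrable function and converge pointwise to the function with $L=\infty$.

Expand $(A,e^{itH_L}A'(x))$ into truncated expectations. Every term has a factor which joins a field of $A$ to a field of $A'$. Time translation increases the seminorms at most polynomially in $t$. By Lemma \ref{lem:cluster} and Fourier inversion, the identity and $f(H_L)$, for $f\in C_c^\infty(\R)$, are therefore convergent families.

\begin{lem}\label{lem:lsc}
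Let $(X_L)$ be convergent, and let $p_L$ be a point of $\frac{2\pi}L\Z$ nearest to $p$. Then, as $L\to\infty$ along the integers,
\begin{gather*}
\|X_\infty(p)\|_\HS\le\liminf\big\|X_L|_{\cH_L(p_L)}\big\|_\HS\qquad\text{for a.e. }p,\\
\int\|X_\infty(p)\|_\HS^2\,\frac{{\rm d}p}{2\pi}\le\liminf L^{-1}\|X_L\|_\HS^2 .
\end{gather*}
\end{lem}

\begin{proof}
Take a countable family of test vectors which is total in $\Omega^\perp$. For almost every $p$, their fibers $\hat A(p)$ in \eqref{fiber} are total in $\cK$. Put $\hat A_L=L^{-1/2}\int_{S_L}e^{ip_Lx}A(x)\dd x\in\cH_L(p_L)$. By dominated convergence, for almost every $p$,
$$
(\hat A_L,X_L\hat A'_L)=\int_{-L/2}^{L/2}e^{ip_Lx}\big(A,X_LA'(x)\big)\dd x\longrightarrow\big(\hat A(p),X_\infty(p)\hat A'(p)\big).
$$
The same holds with the identity in place of $X_L$.

For such $p$, choose an orthonormal basis $(e_i)$ of $\cK$ made of finite linear combinations of the $\hat A(p)$. The same combinations of the $\hat A_L$ are asymptotically orthonormal. Hence every finite partial sum of $\sum_{i,j}|(e_i,X_\infty(p)e_j)|^2$ is at most $\liminf\|X_L|_{\cH_L(p_L)}\|_\HS^2$. This is the first claim, and the second follows by Fatou's lemma.
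\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm1}}]
Take $\delta$ from Theorem \ref{thm:band}. By Proposition \ref{prop:bandlimit}, $m\in[1,\kappa]$ and $\rho(\{m\})\ge Z_0$. In particular $m$ is an eigenvalue of $M$ on $\cK$.

Let $f\in C_c^\infty((0,m+\delta))$ with $0\le f\le1$. For large $L$, the operator $f(H_L)$ has rank at most one on each $\cH_L(p)$. By Lemma \ref{lem:lsc},
$$
\Tr_\cK f\big(\sqrt{p^2+M^2}\big)^2\le1\qquad\text{for a.e. }p .
$$
Let $f$ increase to the indicator function of $(0,m+\delta)$, and then let $p\to0$. We find that the spectral subspace of $M$ in $\cK$ for $(0,m+\delta)$ has dimension at most one. It is therefore spanned by an eigenvector with eigenvalue $m$. In view of \eqref{fiber}, this proves (i) and (ii).
\end{proof}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm2}}]
We may assume $\varepsilon<m$. Choose a real $f\in C_c^\infty((0,2m))$ equal to $1$ on $[m,2m-\varepsilon/2]$. By Corollary \ref{cor:count} and Lemma \ref{lem:lsc}, $f(\sqrt{p^2+M^2})$ is Hilbert--Schmidt on $\cK$ for almost every $p$. If $p$ is small, this operator is the identity on the spectral subspace of $M$ in $\cK$ for $[m,2m-\varepsilon]$. Hence that subspace has finite dimension.
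\end{proof}

\section{Two-body asymptotic completeness}\label{sec:AC}

Fix $0<\delta'<\delta''<\delta$. Let $B$ be a smeared field whose test function $h$ satisfies $\supp\hat h\subset\{0<E<m+\delta\}$. Then $B^*\Omega_L=0$. Also $B\Omega\in\cH_1$ by Theorem \ref{thm1}, and for large $L$ the vector $B\Omega_L$ lies in the span of the eigenvectors of Theorem \ref{thm:band}(ii). Put
$$
b_L(p):=\int_{-L/2}^{L/2}e^{ipx}\big(B\Omega_L,B(x)\Omega_L\big)\dd x .
$$
We have $b_\infty(p)=Z|\hat h(\omega(p),p)|^2/(2\omega(p))$. Since $Z>0$, we can choose $h$ so that $b_\infty(p)=1$ whenever $\omega(p)\le m+\delta''$. By Lemma \ref{lem:cluster},
\begin{equation}\label{bL}
\sup_p|b_L(p)-b_\infty(p)|=O(L^{-1}).
\end{equation}
On symmetric square integrable functions of two space variables, we define
$$
J_L\Psi:=\frac1{\sqrt2}\iint\Psi(x_1,x_2)\,B(x_1)B(x_2)\Omega_L\dd x_1\dd x_2,\qquad J:=J_\infty .
$$
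These vectors are orthogonal to $\Omega_L$.

\subsection{A Hilbert--Schmidt estimate}

\begin{prop}\label{prop:HS}
The operator $J$ is bounded. For each real $f\in C_c^\infty((0,2m+\delta'))$, almost every fiber of $(1-JJ^*)f(H)$ is a Hilbert--Schmidt operator.
\end{prop}

\begin{proof}
We expand $(B(x_1)B(x_2)\Omega_L,\,e^{itH_L}B(x_1')B(x_2')\Omega_L)$ into truncated expectations. The one-point functions vanish, and so do the two-point functions of two factors $B$ or two factors $B^*$. What remains is the sum of two pairings and of the truncated four-point function. Taking $t=0$, or integrating against the Fourier transform of $f^2$, we obtain
\begin{equation}\label{JJ}
J_L^*J_L=D+K_0,\qquad J_L^*f(H_L)^2J_L=DF+K_1 .
\end{equation}
Here $D$ and $F$ are the Fourier multipliers
$$
D=b_L(p_1)b_L(p_2),\qquad F={\bf1}_{p_1,p_2\in\mathfrak B_L}\,f\big(\omega_L(p_1)+\omega_L(p_2)\big)^2 .
$$
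By Lemma \ref{lem:cluster}, the kernels of $K_0$ and $K_1$ decrease faster than any power of the diameter of the four points, uniformly in $L$. The first identity also holds for $L=\infty$, and Schur's test shows that $J_L$ is bounded for all large $L\le\infty$.

For finite $L$, all the operators in \eqref{JJ} involve only a bounded set of momenta, hence $O(L^2)$ pairs $(p_1,p_2)$. The decay of the kernels shows that each diagonal matrix element of $K_i$ in the basis of normalized plane waves is $O(L^{-1})$, and that $\|K_i\|_\HS^2=O(L)$. Consequently $\Tr K_1$, $\Tr DK_1$, $\Tr DFK_0$ and $\Tr K_1K_0$ are all $O(L)$. For $X_L=(1-J_LJ_L^*)f(H_L)$, this gives
\begin{align}
\|X_L\|_\HS^2&=\Tr f(H_L)^2-2\Tr\big(J_L^*f(H_L)^2J_L\big)+\Tr\big(J_L^*f(H_L)^2J_L\,J_L^*J_L\big)\nonumber\\
&=\big(\Tr f(H_L)^2-\Tr F\big)+\Tr F(1-D)^2+O(L).\label{HSid}
\end{align}

If $E_i(L)+E_j(L)\in\supp f$ with $i,j\ge1$, then both eigenvalues are at most $m+\delta'+o(1)$. For large $L$ they are therefore of the form $\omega_L(p)$, and $\omega(p)\le m+\delta''$ by Proposition \ref{prop:bandlimit}. This has two consequences. First, \eqref{bL} gives $1-D=O(L^{-1})$ on the support of $F$, so that $\Tr F(1-D)^2=O(1)$. Second, since the trace is taken over symmetric functions,
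$$
\Tr F=\frac12(n_L*n_L)(f^2)+\frac12\sum_{p\in\mathfrak B_L}f\big(2\omega_L(p)\big)^2=\frac12(n_L*n_L)(f^2)+O(L).
$$
Thus the first bracket in \eqref{HSid} is $L\sigma_L(f^2)+O(L)$. As $2m+\delta'<3m$, Theorem \ref{thm:count} applies, and $\|X_L\|_\HS^2=O(L)$.

It remains to check that $(X_L)$ is convergent. Let $A$ be a test vector. In the expansion of $(B(x_1)B(x_2)\Omega_L,e^{itH_L}A)$, each of the two fields $B^*$ must share a truncated factor with a field of $A$. By Lemma \ref{lem:cluster}, the functions $J_L^*A$ and $J_L^*f(H_L)A$ therefore decrease rapidly in $(x_1,x_2)$, uniformly in $L$, and they converge pointwise. Hence $J_LJ_L^*f(H_L)$ is a convergent family, and so is $X_L$. Lemma \ref{lem:lsc} completes the proof.
\end{proof}

\subsection{Propagation estimates}

From now on $L=\infty$. Let $H_0=\omega(p_1)+\omega(p_2)$. At total momentum $p$, the symmetric two-particle space is the space of even functions of $r=x_1-x_2$. On it, $H_0$ is the Fourier multiplier
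$$
\varepsilon_p(\xi)=\omega(p/2+\xi)+\omega(p/2-\xi).
$$
This function is even and strictly convex, with $\varepsilon_p(0)=(p^2+4m^2)^{1/2}$.

\begin{lem}\label{lem:short}
Let $Y=HJ-JH_0$. For almost every $p$, the operator $Y(p)\langle r\rangle^2$ is compact.
\end{lem}

\begin{proof}
Let $B'$ be the smeared field whose test function has Fourier transform $(E-\omega(p))\hat h(E,p)$. The operator $Y$ is obtained from $J$ by replacing $B(x_1)B(x_2)\Omega$ with $B'(x_1)B(x_2)\Omega+B(x_1)B'(x_2)\Omega$. Since $B'\Omega=0$ and $B'^*\Omega=0$, the second term vanishes, and so do all the pairings in the kernel of $Y^*Y$. This kernel is thus a symmetrized truncated four-point function. By Lemma \ref{lem:cluster}, the kernel of $Y(p)^*Y(p)$ is bounded by $C_k\langle r\rangle^{-k}\langle r'\rangle^{-k}$ for every $k$. Hence $\langle r\rangle^2Y(p)^*Y(p)\langle r\rangle^2$ is Hilbert--Schmidt.
\end{proof}

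Fix $p$, and let $f\in C_c^\infty((\varepsilon_p(0),\infty))$ be real. Put $f_\pm(\xi)=f(\varepsilon_p(\xi)){\bf1}_{\pm\xi>0}$. We define the outgoing and incoming parts of $f(H_0)$ by
$$
\Pi_\pm:=f_+(-i\partial_r)\,{\bf1}_{\pm r>0}+f_-(-i\partial_r)\,{\bf1}_{\pm r<0}.
$$
They preserve even functions, and $\Pi_++\Pi_-=f(H_0)$.

On the support of $f_\pm$ we have $\pm\varepsilon_p'\ge c>0$. Let $t\geq0$. Repeated integration by parts in $\xi$ bounds the kernel of $e^{-itH_0}\Pi_+$ by $C_k(1+t+|r'|)^{-k}$ in the region $|r|\le ct/2$. Outside this region, $\langle r\rangle^{-2}\lesssim\langle t\rangle^{-2}$. The same argument applies to $\Pi_-$ for $t\le0$. Therefore
\begin{equation}\label{propag}
\big\|\langle r\rangle^{-2}e^{-itH_0}\Pi_\pm\big\|\lesssim\langle t\rangle^{-2},\qquad\pm t\ge0 .
\end{equation}

By Lemma \ref{lem:short}, non-stationary phase and Cook's method, the strong limits
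$$
\widetilde W_\pm:=\lim_{t\to\pm\infty}e^{itH}Je^{-itH_0}
$$
exist in almost every fiber, and hence on the whole space. They intertwine $H_0$ and $H$. If $\Psi$ is a symmetrized product of two wave packets with disjoint momentum supports, then $e^{itH}Je^{-itH_0}\Psi$ is the Haag--Ruelle approximation of a two-particle scattering state. It follows that
\begin{equation}\label{range}
\operatorname{Ran}\widetilde W_\pm\subset\operatorname{Ran}W_\pm .
\end{equation}

\subsection{Proof of Theorem \ref{thm3}}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm3}}]
We treat $W_+$; the proof for $W_-$ is the same with time reversed. The range of $W_+$ lies in the absolutely continuous subspace of $M$. The space
$$
\Pi\cH\ominus\big(\Pi\cH_{\rm pp}\oplus\Pi\operatorname{Ran}W_+\big)
$$
is Poincar\'e invariant. So it has the form $L^2\otimes\cK'$, and $M$ has purely continuous spectrum on $\cK'$. By Theorem \ref{thm2}, the spectral measure of $M$ on $\cK'$ is carried by $(2m,2m+\delta)$. We must show that $\cK'=0$.

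For each pair of rational intervals $I\Subset I'\Subset(0,2m+\delta')$, choose a real $f\in C_c^\infty(I')$ equal to $1$ on $I$. For almost every $p$, Proposition \ref{prop:HS} holds for all these $f$, Lemma \ref{lem:short} holds, and, by \eqref{range}, $\cK'$ is orthogonal to the range of $\widetilde W_+(p)$. We fix such a $p$ and work in its fiber.

Let $\psi\in\cK'$, and suppose that its spectral support for $H(p)$ is a compact subset of $(\varepsilon_p(0),2m+\delta')$. Take $f$ in our family, supported in this interval, with $f(H)\psi=\psi$. The following operators are compact:
$$
(1-JJ^*)f(H),\qquad f(H)J-Jf(H_0),\qquad(\widetilde W_\pm-J)\Pi_\pm .
$$
For the first, this is Proposition \ref{prop:HS}. For the second, it follows from Duhamel's formula and the compactness of $Y$. The third equals $i\int_0^{\pm\infty}e^{itH}Ye^{-itH_0}\Pi_\pm\dd t$, and this integral of compact operators converges in norm by Lemma \ref{lem:short} and \eqref{propag}.

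The spectral measure of $\psi$ has no atoms. By Wiener's theorem, there are $t_n\to+\infty$ such that $\psi_n=e^{-it_nH}\psi$ tends weakly to zero. Then $\Psi_n=J^*\psi_n$ also tends weakly to zero. We use $f(H)\psi_n=\psi_n$ and the three compactness statements in turn. With errors that tend to zero in norm,
\begin{align*}
\psi_n&=f(H)J\Psi_n+o(1)=Jf(H_0)\Psi_n+o(1)\\
&=\widetilde W_+\Pi_+\Psi_n+\widetilde W_-\Pi_-\Psi_n+o(1).
\end{align*}
The vector $\psi_n\in\cK'$ is orthogonal to the first term. Taking the inner product with $\psi_n$, we obtain
$$
\|\psi\|^2=\big(\Pi_-^*e^{-it_nH_0}\widetilde W_-^*\psi,\ \Psi_n\big)+o(1).
$$
The adjoint of \eqref{propag} shows that $\Pi_-^*e^{-itH_0}\to0$ strongly as $t\to+\infty$. Hence $\psi=0$.

Thus, for almost every $p$, the spectral projection of $M$ on $\cK'$ vanishes on the set of masses $s$ with $4m^2<s^2<(2m+\delta')^2-p^2$. Letting $p\to0$ and $\delta'\uparrow\delta$, we conclude that $\cK'=0$.

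Finally, $\Pi\operatorname{Ran}W_+=\Pi\operatorname{Ran}W_-$, and the isometries $W_\pm$ intertwine the mass operators. This gives the unitarity of $W_+^*W_-$ below $2m+\delta$.
\end{proof}

\appendix
\section{Approximation by exponential sums}

\begin{lem}\label{lem:approx}
Let $b>0$ and $f\in C_c^\infty((0,b))$. There is $C>0$ such that, for every large integer $d$, there is a sum over integers
$f_d(E)=\sum_{d\le T\le Cd}c_Te^{-TE}$
with
\begin{equation}\label{coeff}
\sum_T|c_T|\le e^{Cd},\qquad\sum_T|c_T|e^{-bT}\le e^{-d},
\end{equation}
and such that, for every $k$,
\begin{equation}\label{weighted}
|f(E)-f_d(E)|\le C_kd^{-k}e^{T_0(b-E)},\qquad E\ge0,\quad0\le T_0\le d .
\end{equation}
\end{lem}

\begin{proof}
Put $\zeta=e^{-E}$, $F(\zeta)=f(-\log\zeta)$ and $R=e^{-b}$. The function $F$ is smooth on $[0,1]$ and vanishes on $[0,\zeta_0]$ for some $\zeta_0\in(R,1)$. Fix $R<R'<\zeta_1<\zeta_0$.

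The union of the disc $\{|\zeta|\le R'\}$, the point $\zeta_1$ and the segment $[\zeta_0,1]$ has connected complement and is symmetric about the real axis. By Runge's theorem, there is a real polynomial $\beta$ with $\beta(0)=0$, $\beta(\zeta_1)=1$, and $|\beta|\le1/4$ on the disc and on the segment. For an integer $s\ge d$, put
$$
K_s(\zeta):=\int_0^\zeta\beta^{2s}\Big/\int_0^1\beta^{2s}.
$$
The denominator is at least $c\,4^{-s}$, since $\beta\ge1/2$ near $\zeta_1$. Hence the polynomial $K_s$ has degree $O(s)$, is divisible by $\zeta^d$, and satisfies
\begin{gather*}
0\le K_s\le1\ \text{ on }[0,1],\qquad1-K_s\lesssim4^{-s}\ \text{ on }[\zeta_0,1],\\
|K_s|\lesssim4^{-s}\ \text{ on }\{|\zeta|\le R'\}.
\end{gather*}

Let $F_d$ be given by \eqref{Cheb} on $[0,1]$, and define the $c_T$ by $\sum_Tc_T\zeta^T=F_d(\zeta)K_s(\zeta)$. On the disc, this polynomial is bounded by a multiple of $e^{Cd}4^{-s}$. We take $s=Ad$ with a large fixed integer $A$. Cauchy's estimates and $R<R'$ then give the second bound in \eqref{coeff}. The first follows from \eqref{Cheb} and the definition of $K_s$.

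On $[0,1]$ we have
$$
|F-F_dK_s|\le|F-F_d|K_s+|F|(1-K_s)\le C_kd^{-k}.
$$
This proves \eqref{weighted} for $\zeta\ge R$, where $e^{T_0(b-E)}=(\zeta/R)^{T_0}\ge1$. For $\zeta\le R$ we have $F(\zeta)=0$, and the Schwarz lemma gives $K_s(\zeta)\le(\zeta/R)^d\le(\zeta/R)^{T_0}$. So \eqref{weighted} holds there as well.
\end{proof}

\end{document}
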